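\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\GW}{\operatorname{GW}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title{Refined count for real rational curves on K3 surfaces}
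\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Enumerative geometry, refined invariants, real K3 surfaces, holomorphic discs}

\begin{abstract}
In this paper we attach a quantum class to the oriented real rational curves with null-homologous real part on a real K3 surface, in analogy with the toric constructions of G.~Mikhalkin and T.~Blomme. We then compute the signed number of curves with a given quantum class. On a real component of genus $g$ with primitive homology class, these numbers are the coefficients of the quasi-Jacobi form $G^g/(\Theta^2\Delta)$. For $g=0$ they give back the refined invariants of G\"ottsche and Shende. The result follows from a Yau--Zaslow formula for holomorphic discs with boundary on a special Lagrangian surface of arbitrary genus.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Refined counts, complex and real}

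The refined curve counts of L.~G\"ottsche and V.~Shende \cite{GS} are Laurent polynomials built from relative Hilbert schemes. On toric surfaces they have a tropical counterpart, due to F.~Block and G\"ottsche \cite{BG}. G.~Mikhalkin \cite{Mi} found that tropical refined invariants also count real curves. The logarithmic area enclosed by an oriented real rational curve with real boundary points takes discrete values, and this \emph{quantum index} plays the role of the exponent. T.~Blomme \cite{Bl1} extended the tropical invariants to every dimension, where the index becomes a lattice vector called the \emph{quantum class}. His motivation was the classical meaning of refined invariants, and he related his polynomials to real curves in \cite{Bl2}. I.~Itenberg and E.~Shustin \cite{IS} treated real curves of genus one and two.

These real counts take place in toric varieties, and rely on a holomorphic $2$-form on the torus. K3 surfaces also carry such a form, and they are the surfaces on which curves were first counted with Hilbert schemes. By the Yau--Zaslow formula \cite{YZ,Be,BL}, a primitive linear system of arithmetic genus $h$ on a general K3 surface contains $e_h$ rational curves, where
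$$\sum_{h}e_hq^{h-1}=\frac1\Delta,\qquad \Delta=q\prod_{m\geqslant1}(1-q^m)^{24}.$$
V.~Kharlamov and R.~R\u asdeaconu \cite{KR} computed the total signed number of real rational curves, which only depends on $h$ and on the Euler characteristic of the real locus. The purpose of this paper is to refine the real count by a quantum class, and to compute the refinement in closed form.

\subsection{The quantum class on a K3 surface}
\label{sec:quantum}

Let $X$ be a K3 surface with a real structure $c$. We assume that $\operatorname{Pic}X=\ZZ H$ with $H$ effective, and that the rational curves of $|H|$ are nodal. By a theorem of X.~Chen \cite{Ch}, this holds for a very general polarized real K3 surface. Choose a holomorphic symplectic form $\Phi$ with $c^*\Phi=\overline\Phi$. Then $\re\Phi$ is an area form on $\RR X$, studied by Itenberg and Mikhalkin in \cite{IM}. We use it to orient $\RR X$, and we fix a component $L$ of $\RR X$, of genus $g$.

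An \emph{oriented real rational curve on $L$} is a real rational curve $C\in|H|$ whose normalization has a real circle mapped to $L$, together with one of the two discs $D$ bounded by this circle. Suppose that $\partial D$ is null-homologous in $L$. It then bounds an integral $2$-chain $\Sigma$ in $L$, unique up to multiples of $L$. Exactly one choice satisfies $0<\Area\Sigma<\Area L$, see Lemma \ref{lem:rotation}. The \emph{quantum class} of the oriented curve is
$$\beta=[D]-[\Sigma]\in H_2(X,\ZZ).$$
By construction it satisfies
\begin{equation}
\label{eq:quantum}
\beta-c_*\beta=H,\qquad -\Area L<\int_\beta\re\Phi<0.
\end{equation}
We give $C$ the sign $(-1)^k$, where $k$ is its number of hyperbolic nodes. This is the Welschinger sign of $C$ multiplied by the constant $(-1)^{H^2/2+1}$.

\subsection{Main results}

Consider the series
$$\Theta^2=(y-2+y^{-1})\prod_{m\geqslant1}\frac{(1-yq^m)^2(1-y^{-1}q^m)^2}{(1-q^m)^4},$$
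$$G=\Theta^2\cdot\Big(\frac{y}{(1-y)^2}+\sum_{k,m\geqslant1}m(y^m+y^{-m})q^{km}\Big).$$
The second factor of $G$ is the Weierstrass function deprived of its constant term in $y$. We define integers $a_g(h,n)$ by the expansion in $\ZZ((y))((q))$
$$\sum_{h,n}a_g(h,n)\,q^{h-1}y^n=\frac{G^g}{\Theta^2\Delta}.$$

\begin{theom}[\ref{thm:real}]
Assume that the class of $L$ is primitive in $H_2(X,\ZZ)$, and let $\beta$ satisfy \eqref{eq:quantum}. The signed number of oriented real rational curves on $L$ with quantum class $\beta$ is $a_g(h,n)$, where $\beta^2=2h-2$ and $\beta\cdot L=n$.
\end{theom}

Thus a single series governs the refined counts for all degrees and all real K3 surfaces with such a component of genus $g$. The theorem is a particular case of a statement in which no real structure appears. After a hyperk\"ahler rotation, $L$ becomes a complex curve. Conversely, a smooth curve $L$ in a K3 surface is special Lagrangian for a circle of rotated complex structures. The number $N(\gamma)$ of discs of class $\gamma\in H_2(X,L)$ that are holomorphic for one of them is the reduced open Gromov--Witten invariant of Y.-S.~Lin \cite{Lin1,Lin2}.

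\begin{theom}[\ref{thm:discs}]
Let $X$ be a K3 surface with holomorphic symplectic form $\Omega$ and K\"ahler form $\kappa$, and let $L\subset X$ be a smooth connected curve of any genus $g$. Let $\beta$ be such that $(L,\beta)$ is a basis of a primitive sublattice, $\Omega(\beta)\neq0$ and $-\kappa(L)<\kappa(\beta)<0$. Then the image $\gamma$ of $\beta$ in $H_2(X,L)$ satisfies $N(\gamma)=a_g(h,n)$, where $\beta^2=2h-2$ and $\beta\cdot L=n$.
\end{theom}

The proof plays two constraints against each other. First, adding $L$ to $\beta$ does not change $\gamma$. This forces the generating series $Z_g$ of the invariants, multiplied by $\Theta^2\Delta$, to be a theta function of index $g$. Second, we cut the K3 surface along a long neck, with some handles of $L$ on each side. A disc whose boundary crosses the neck splits into two independent pieces, and therefore the second differences of the sequence $(Z_g)$ form a geometric progression. Theta functions of different indices are linearly independent, so $(Z_g)$ itself is geometric.

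\subsection{Motivations and earlier work}

For $g=0$, the number $a_0(h,n)$ is the Euler characteristic of a relative Hilbert scheme, by the formula of T.~Kawai and K.~Yoshioka \cite{KY}. Moreover, $(y-2+y^{-1})\sum_na_0(h,n)y^n$ is the G\"ottsche--Shende refinement of $e_h$ \cite{GS}. The introduction of \cite{Bl1} discusses two possible meanings of refined invariants, through Hilbert schemes and through real curves. Theorem \ref{thm:real} shows that they agree on the spherical components of K3 surfaces, and that each handle of the real locus contributes one factor $G$.

The closest earlier result is due to Lin \cite{Lin2}. He proved a wall-crossing formula for $N(\gamma)$, observed that the argument applies in any genus, and expressed $N(\gamma)$ in terms of closed invariants when $L$ is a sphere. The case $g=0$ of Theorem \ref{thm:discs} is essentially his formula, and Theorem \ref{thm:stokes} and the wall-crossing in Proposition \ref{prop:invariance} follow his approach. He finds the initial value of $N(\gamma)$ by deforming $X$ until $\Omega(\gamma)=0$. For $g\geqslant2$ the Hodge index theorem forbids such a deformation when $(2g-2)\beta^2>(\beta\cdot L)^2$, and to our knowledge no formula was known in this range.

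The series $G^g/(\Theta^2\Delta)$ appears in the work of G.~Oberdieck \cite[Theorem 1.2]{Ob}. It is the generating series of the virtual Euler characteristics of Quot schemes of the ideal sheaf of $g$ points on a K3 surface. Theorem \ref{thm:discs} therefore identifies disc counts with these Euler characteristics, in line with mirror symmetry. We do not use his result in the proof. The classes that we degenerate are modelled on those of J.~Bryan and N.~C.~Leung \cite{BL}, and a similar neck is used for closed curves in \cite{LL}.

\begin{rem}
We only treat curves with null-homologous boundary. Other disc counts jump when discs bubble off \cite{Lin1}, and the jump is weighted by the intersection form of $H_1(L)$, which plays the role of the $2$-form in \cite{Bl1}. We also leave out the components with non-primitive class. For a real K3 surface one has $L^2=2g-2\leqslant18$, and smooth elliptic curves are primitive, so this restriction is empty unless $g\in\{5,9,10\}$.
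\end{rem}

\subsection{Plan of the paper}

Section \ref{sec:discs} sets up disc counts in families of almost complex structures. Section \ref{sec:problem} defines $N(\gamma)$ and proves an invariance statement. In Section \ref{sec:neck} we stretch a Kummer surface to compare different genera. Section \ref{sec:formula} deduces the two theorems, and Section \ref{sec:examples} contains examples. Two analytic proofs are postponed to the appendices. Virtual perturbations, for which we rely on K.~Fukaya \cite{F1,F2}, are only used in Appendix \ref{app:stokes}.

\section{Holomorphic discs in families}
\label{sec:discs}

\subsection{Tame structures}

In this section $X$ is the smooth manifold underlying a K3 surface, and $L\subset X$ is a closed connected oriented surface. A class $\gamma\in H_2(X,L)$ is \emph{admissible} if it is the image of some $\beta\in H_2(X)$ such that $(L,\beta)$ is a basis of a primitive sublattice. Then $\gamma$ is primitive and $\partial\gamma=0$. The classes $\beta+jL$, for $j\in\ZZ$, are the \emph{lifts} of $\gamma$.

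A \emph{tame structure} is an almost complex structure with vanishing Maslov class on $(X,L)$ which is tamed by some symplectic form vanishing on $L$. Stable discs and spheres have no marked point. A stable sphere attached to a constant disc counts as a stable disc. A curve is \emph{simple} if its injective points are dense.

\begin{lem}
\label{lem:generic}
Let $\gamma$ be admissible. Along a generic path of tame structures there is no non-constant sphere, and there is no non-constant disc at the ends. The stable discs of class $\gamma$ are finitely many, and they are smooth, simple, and regular in the family. In a generic two-parameter family, every stable sphere in a lift $\beta$ of $\gamma$ is smooth and simple, so that $\beta^2\geqslant-2$.
\end{lem}

\begin{proof}
For a fixed structure, simple discs and spheres have expected dimension $-1$ and $-2$. The usual transversality argument \cite{MS} applies to one simple curve. It also applies to a pair of simple curves with different images. Indeed, one of them has an injective point outside the image of the other. Perturbations near this point kill its component of the cokernel, and any injective point of the other curve does the rest.

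Hence, along a generic path, there are no spheres and the simple discs are regular. Moreover, all simple discs for a given structure have the same image, and thus the same class. By L.~Lazzarini's theorem \cite{La}, the class of a non-constant disc is a positive integral combination of classes of simple discs which cover its image. As $\gamma$ is primitive, a stable disc of class $\gamma$ has only one component, which is simple. Finiteness follows from Gromov compactness. The argument for spheres is the same, and the inequality is the adjunction formula.
\end{proof}

\subsection{Counts along paths}

A spin structure on $L$ orients the moduli spaces of discs \cite[Chapter 8]{FOOO}. When $\partial\gamma=0$ the orientation does not depend on this choice. For a generic oriented path $\Gamma$, let $\cN(\Gamma,\gamma)$ be the signed number of discs of class $\gamma$ along $\Gamma$.

Consider a family of tame structures over an oriented rectangle $P$, and a lift $\beta$ with no stable sphere over $\partial P$. We denote by $\GW(P,\beta)$ the family Gromov--Witten invariant, which is the signed number of spheres of class $\beta$ after a generic perturbation. It does not involve $L$, and it vanishes if $\beta^2<-2$. The next statement is proved in Appendix \ref{app:stokes}.

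\begin{theo}
\label{thm:stokes}
Let $\gamma$ be admissible. If the family is generic along $\partial P$, then
\begin{equation}
\label{eq:stokes}
\cN(\partial P,\gamma)=\pm\sum_{\beta}(\beta\cdot L)\GW(P,\beta),
\end{equation}
where the sign is universal and $\beta$ runs over the lifts of $\gamma$ with $\beta^2\geqslant-2$.
\end{theo}

\begin{defi}
A path is \emph{good} for $\gamma$ if there is no stable disc of class $\gamma$ at its ends, and no stable sphere along it in a lift $\beta$ with $\beta^2\geqslant-2$.
\end{defi}

Both conditions are open, by Gromov compactness. Applying \eqref{eq:stokes} to thin rectangles shows that all small generic perturbations of a good path $\Gamma$ have the same count, which we denote by $\cN(\Gamma,\gamma)$. Formula \eqref{eq:stokes} then holds for every rectangle with good sides.

\section{Disc problem and first invariance}
\label{sec:problem}

\subsection{Enumerative problem}

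Let $X$ be a K3 surface with holomorphic symplectic form $\Omega$ and K\"ahler form $\kappa$. We write $\Omega(\beta)$ and $\kappa(\beta)$ for their periods. The forms $\kappa$, $\re\Omega$ and $\im\Omega$ are self-dual and pointwise orthogonal. Let $J(\Omega,\kappa)$ be the orthogonal almost complex structure whose fundamental form is a positive multiple of $\re\Omega$. It is determined by the oriented plane spanned by $\kappa$ and $\im\Omega$, and these two forms vanish on its complex lines. It is integrable when $\kappa$ is Ricci-flat.

Let $L\subset X$ be a smooth connected curve of genus $g$. Then $\Omega|_L=0$. The structure $J(\Omega,\kappa)$ has a nowhere vanishing $(2,0)$-form $f\kappa-i\im\Omega$ with $f>0$, which is real on $L$. It is therefore a tame structure.

Let $\gamma$ be admissible. Assume that $\Omega(\gamma)\neq0$, and that $\kappa(\beta)\neq0$ for all lifts with $\beta^2\geqslant-2$. We normalize $\Omega$ so that $\Omega(\gamma)>0$. The path
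$$\theta\longmapsto J(e^{-i\theta}\Omega,\kappa),\qquad |\theta|\leqslant\theta_0,$$
is good for small $\theta_0>0$, and its stable discs of class $\gamma$ all occur at $\theta=0$. We denote its count by $N(\gamma)$.

\begin{prob}
What is the value of $N(\gamma)$?
\end{prob}

\subsection{Signs of the solutions}

\begin{lem}
\label{lem:sign}
Assume that $\kappa$ is Ricci-flat. Let $u$ be an immersed $J(\Omega,\kappa)$-holomorphic disc of class $\gamma$ whose boundary has $k$ transverse double points and no other multiple point. Then $u$ is regular in the family, and its sign is $(-1)^k$ times a universal constant.
\end{lem}

We choose the orientation conventions so that this constant is $1$.

\begin{proof}
After scaling $\kappa$, the form $\kappa-i\im\Omega$ is holomorphic symplectic for $J(\Omega,\kappa)$, and it is a positive area form on $L$. Contraction with $du$ gives an exact sequence
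$$0\longrightarrow TD\longrightarrow u^*TX\longrightarrow K_D\longrightarrow0,$$
where the outer terms carry their standard oriented real boundary conditions. On $TD$ the operator $\bar\partial$ is onto, and its kernel consists of reparametrizations. On $K_D$ it is injective, and $\alpha\mapsto\im\int_D\alpha$ identifies its cokernel with $\RR$. By the quaternion relations, the $\theta$-derivative of the equation is sent to a fixed non-zero multiple of $\int_Du^*\re\Omega$. Hence $u$ is regular.

These linear data are the same for all discs, up to contractible choices. The sign is therefore universal if $TL|_{\partial D}$ is framed by the tangent vector of the boundary. The actual sign differs from this one by $(-1)^p$, where $p\in\ZZ/2$ compares the tangent framing with the spin structure. By D.~Johnson \cite{Jo}, for an embedded multicurve the sum of $p$ and the number of components, modulo $2$, only depends on the homology class. Smoothing a double point preserves $p$ and changes the number of components by one. As $\partial\gamma=0$, the parity of $p+k$ is constant.
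\end{proof}

\subsection{Invariance statement}

Set $e(\beta)=e_h$ if $\beta^2=2h-2$, with $e_h=0$ for $h<0$. We write $[\,\cdot\,]$ for the truth value, $0$ or $1$, of an inequality.

\begin{prop}
\label{prop:invariance}
There are integers $N_g(h,n)$ and a universal sign $\varepsilon$ with the following property. Let $\beta$ be a lift of $\gamma$, with $\beta^2=2h-2$ and $\beta\cdot L=n$, and set $\beta_j=\beta+jL$. Then
\begin{equation}
\label{eq:chamber}
N(\gamma)=N_g(h,n)-\varepsilon\sum_{j\in\ZZ}(\beta_j\cdot L)\,e(\beta_j)\big([\kappa(\beta_j)>0]-[j>0]\big).
\end{equation}
\end{prop}

The sum is finite since $\kappa(L)>0$, and it vanishes if $-\kappa(L)<\kappa(\beta)<0$.

\begin{proof}
We first show that the value of $N_g(h,n)$ read from \eqref{eq:chamber} is constant along a generic path $(\Omega_r,\kappa_r,L_r)$ with $\Omega_r(\gamma)>0$. Apply \eqref{eq:stokes} to rectangles in the variables $(r,\theta)$. The number $N(\gamma)$ can only change where some $\kappa_r(\beta_j)$ changes sign. Suppose that it goes from negative to positive at $r=0$. On a small rectangle, deform linearly the pair of forms that defines the almost complex structure,
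$$\big(\kappa_r,\ \im e^{-i\theta}\Omega_r\big)\quad\text{to}\quad\big(\kappa'+r\re e^{-i\theta}\Omega_0,\ \im e^{-i\theta}\Omega_0\big),$$
where $\kappa'$ is the Ricci-flat form in the class of $\kappa_0$. During the deformation the two periods on $\beta_j$ keep the signs of $r$ and $-\theta$, so no sphere of class $\beta_j$ crosses the boundary. The final family is a neighborhood, in a twistor sphere, of the only point where $\beta_j$ can be effective. By \cite{BL}, the genus zero invariant of the twistor family in a primitive class $\beta_j$ is $e(\beta_j)$. Thus $N(\gamma)$ jumps by $-\varepsilon(\beta_j\cdot L)e(\beta_j)$ for a universal sign $\varepsilon$, in agreement with \eqref{eq:chamber}.

It remains to connect two sets of data with the same $(g,h,n)$. A primitive embedding of an even lattice of rank two in the K3 lattice is unique up to isometry \cite[Theorem I.2.9]{BHPV}. Its orthogonal complement contains a hyperbolic plane, on which $-1$ reverses the orientation of positive three-planes. We can thus choose markings for which the vectors $L$, $\beta$ and the orientations agree.

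By the Torelli theorem and the surjectivity of the period map \cite[Chapter VIII]{BHPV}, the data $(\Omega,[\kappa])$ correspond, up to scalars, to a positive three-plane orthogonal to no $(-2)$-class. The class $[\kappa]$ is recovered as the projection of $L$ to this plane. The space of positive three-planes is connected. The planes orthogonal to $L$ have codimension three, and for each $\alpha\notin\ZZ L$ the condition $\Omega(\alpha)=0$ has codimension two. Hence the two planes are joined by a generic path in the interior of which the Picard group is $\ZZ L$. All along this path, $|L|$ has dimension $g$ and its general member is smooth and connected \cite{SD}. The smooth members form a connected open subset of $|L|$, and the K\"ahler forms in a class form a convex set. The path therefore lifts to a path joining the two sets of data.
\end{proof}

We set $Z_g=\sum_{h,n}N_g(h,n)q^{h-1}y^n$. The next section exhibits data for every triple $(g,h,n)$. Comparing \eqref{eq:chamber} for the lifts $\beta$ and $\beta+L$ gives
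\begin{equation}
\label{eq:shift}
N_g(h,n)=N_g(h',n')-\varepsilon n'e_{h'},\qquad (h',n')=(h+n+g-1,\ n+2g-2).
\end{equation}

\section{Dependence on the genus}
\label{sec:neck}

\subsection{A Kummer surface with a long neck}

Let $Y$ be the minimal resolution of $(\CC/i\ZZ\times\CC/\ZZ[i])/\pm1$. We use the coordinates $\xi=x+ia$ and $\eta=\varphi-ib$, so that the end of $Y$ is $\{x>0\}$ with $(a,\varphi,b)\in(\RR/\ZZ)^3$. Set
$$\Omega=d\xi\wedge d\eta,\qquad\omega=\re\Omega=dx\wedge d\varphi+da\wedge db.$$
Choose a K\"ahler form $\kappa$ equal to $dx\wedge da-d\varphi\wedge db$ for $x\geqslant1/2$, and for which the exceptional curves have area less than $1$. The functions
$$z=e^{-2\pi(x-2+i\varphi)},\qquad v=a+ib\in E:=\CC/\ZZ[i]$$
are $J(\Omega,\kappa)$-holomorphic there. They identify $\{x\geqslant2\}$ with $\{0<|z|\leqslant1\}\times E$. Let $A\subset E$ be the circle $b=0$. The proper transform $S$ of $\{\eta=0\}$ meets this region in $(0,1]\times A$.

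Fix distinct points $\xi_1,\xi_2,\dots$ with real part in $(1/2,1)$. For small $t>0$, let $L_k\subset Y$ be the Lagrangian surgery \cite{Po} of $S$ with the tori $\{\xi=\xi_i\}$ for $i\leqslant k$. Explicitly, put $\zeta=\xi-\xi_i$ and replace $\{\zeta\eta=0\}$ by $\{\zeta\eta=t\}$ near the node. Its two ends are the graphs $\re(\eta\,d\zeta)=t\,d\log|\zeta|$ and $\re(\zeta\,d\eta)=t\,d\log|\eta|$, and we cut off the logarithms at a radius independent of $t$. The surface $L_k$ is $\omega$-Lagrangian, has genus $k$, and agrees with $S$ for $x\geqslant1$.

For $\ell>4$ and $s\in\RR$, glue the regions $\{x<\ell-1\}$ of two copies $Y_-$ and $Y_+$ of $Y$ by $\xi_-+\xi_+=\ell+is$ and $\eta_-+\eta_+=0$. The result is a Kummer surface $X_{\ell,s}$, which carries $\Omega$ and $\kappa$, and only depends on $s$ modulo $\ZZ$. On its \emph{neck} $\{x_\pm\geqslant2\}$ one has
\begin{equation}
\label{eq:neck}
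z_-z_+=\delta^2,\qquad v_-+v_+=s,\qquad\text{where }\delta=e^{-\pi(\ell-4)}.
\end{equation}
The two copies of $S$ form a $(-2)$-curve, still denoted by $S$. The neck contains the tori $E$, $T$ and $T'$, with respective coordinates $(a,b)$, $(\varphi,-b)$ and $(a,\varphi)$. They span an isotropic lattice $\Lambda$, and $S\cdot T=1$, $S\cdot E=S\cdot T'=0$. The periods are as follows, where ``const'' means independent of $\ell$ and $s$:
$$\Omega(E)=1,\quad\Omega(T')=i,\quad\Omega(T)=\Omega(S)=0,$$
$$\kappa(T)=1,\quad\kappa(E)=\kappa(T')=0,\quad\kappa(S)=\ell+\text{const}.$$
The surfaces $L_{g_-}\subset Y_-$ and $L_{g_+}\subset Y_+$ form a closed Lagrangian surface $L$ of genus $g=g_-+g_+$ and class $S+gT$.

As $Y$ is simply connected, the circle $\{x=2,\ v=0\}$ bounds a chain $K_\pm$ in $Y_\pm$. Join these chains by the cylinder in the neck on which $b=0$ and $a_-$ goes linearly from $0$ to $s$. This gives a class $\beta_*$ with $\beta_*\cdot E=1$ and $\beta_*\cdot T=\beta_*\cdot T'=0$. It satisfies $\Omega(\beta_*)=\ell+is+\text{const}$ and $\kappa(\beta_*)=\text{const}$. Adding to $K_-$ an exceptional curve if needed, and then multiples of $T$ and $E$, we arrange that
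$$\kappa(\beta_*)\notin\ZZ,\qquad\beta_*\cdot S=0,\qquad\beta_*^2=-2.$$
The class $\beta_{h,n}=\beta_*+hE+nT$ has square $2h-2$ and satisfies $\beta_{h,n}\cdot L=n$. Pairing with $E$ and $T$ shows that its image $\gamma_{h,n}$ is admissible. Increasing $s$ by $1$ adds $T'$ to it.

\begin{lem}
\label{lem:model}
Fix $\ell$ and $g_\pm$, and set $\nu=S+(2-g)T$. For small $t$ there are K\"ahler K3 structures $(\Omega_t,\kappa_t)$ on $X_{\ell,s}$, smooth in $s\in\RR/\ZZ$, for which $L$ is a complex curve. They converge uniformly to $(\Omega,\kappa)$ as $t\to0$, and they satisfy
$$\kappa_t(T')=0,\qquad[\Omega_t]=[\Omega]+\tau\nu+\mu[\overline\Omega],$$
with $\tau\in i\RR$ and $\mu\in\RR$ independent of $s$.
\end{lem}

\begin{proof}
For small $\tau\in\CC$, put $\mu=-\tau^2\nu^2/(2\,\Omega\cdot\overline\Omega)$. By the local Torelli theorem, $X_{\ell,s}$ has a unique small deformation with the above period. As $\nu$ is monodromy invariant, these deformations form a family over $s\in\RR/\ZZ$. The class $S+gT$ is orthogonal to $\nu$, so it stays algebraic. On $X_{\ell,s}$ it has $h^0=g+1$ and no higher cohomology. Hence the nodal curve made of $S$ and the $g$ tori extends to a family of curves $C_{s,\tau}$.

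By the holomorphic Morse lemma, near the $i$-th node $C_{s,\tau}$ has equation $\zeta'\eta'=t_i(s,\tau)$, in coordinates that tend to $(\zeta,\eta)$ as $\tau\to0$. The class $T$ is represented by a punctured torus in $C_{s,\tau}$ together with the vanishing disc of this node. Its period is $\tau$, so that $\tau=\pm2\pi i\,t_i(1+o(1))$, with the same sign at all nodes. Choose $\tau=\pm2\pi it$ with this sign, and multiply $\eta'$ by $t/t_i=1+o(1)$. Then $C_{s,\tau}$ has the same equation as $L$ near the nodes, and it is $C^\infty$-close to $L$ elsewhere. Hence some family of diffeomorphisms $C^\infty$-close to the identity takes $L$ to $C_{s,\tau}$, and we pull back the complex structure.

K\"ahler forms persist under small deformations. The isotropic class $T'$ is not in the span of $\re\Omega$ and $\im\Omega$, so a small $(1,1)$-correction achieves $\kappa_t(T')=0$. A partition of unity in $s$ makes the choice periodic.
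\end{proof}

\subsection{Counting along the twisting parameter}

Let $J_\pm$ be $\omega$-tame perturbations of $J(\Omega,\kappa)$ on $Y_\pm$, equal to it for $x\geqslant2$. They define a tame structure $J_{\ell,s}$ on $(X_{\ell,s},L)$ which does not depend on $g_\pm$. The family is periodic in $s$, and the classes $\beta_{h,n}+jL+kT'$ all have the same area. By Gromov compactness, the stable discs of class $\gamma_{h,n}$ and the stable spheres in its lifts only occur for $s$ in a bounded set. The bound is uniform in compact families of such periodic paths. We denote by $m_\ell(h,n)$ the count of $s\mapsto J_{\ell,s}$ over a large interval, whenever this path is good.

\begin{prop}
\label{prop:compare}
Fix an integer $M$, and consider only $g\leqslant M$ and $|h|\leqslant M$. There are $\ell_0$ and $t$ such that the following holds for all small enough perturbations $J_\pm$.
\begin{enumerate}[label=(\roman*)]
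\item For $\ell=\ell_0$ the path is good, and $m_{\ell_0}(h,n)=-N_g(h,n)+\varepsilon ne_h[\kappa(\beta_{h,n})>0]$.
\item If $\ell\geqslant\ell_0$ and the path is good, then $m_\ell(h,n)+N_g(h,n)$ does not depend on $g_\pm$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\beta=\beta_{h,n}+jL$ with $j\neq0$ and $\beta^2\geqslant-2$. This inequality reads $h+jn+j^2(g-1)\geqslant0$, and gives $\operatorname{sgn}(j)\,n\geqslant-|h|-|j|g$. Therefore
\begin{equation}
\label{eq:far}
\operatorname{sgn}(j)\,\kappa(\beta)\geqslant\kappa(S)-|h|\,\kappa(T)-|\kappa(\beta_*+hE)|.
\end{equation}
Choose $\ell_0$ such that, for $\ell\geqslant\ell_0$, the right-hand side exceeds $\ell/2$ and $0<\omega(\beta_{h,n})\leqslant2\ell$. Let $d\leqslant1/2$ be the distance from $\kappa(\beta_*)$ to $\ZZ$. Structures close enough to $J(\Omega,\kappa)$ satisfy $|\kappa|\leqslant\frac{d}{4\ell_0}\,\omega$ on their complex lines. For them, a stable sphere in a lift $\beta$ has $|\kappa(\beta)|\leqslant d\ell/2\ell_0$. Among the lifts with $\beta^2\geqslant-2$, this excludes those with $j\neq0$ for all $\ell\geqslant\ell_0$, and all of them for $\ell=\ell_0$.

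Now take $\ell=\ell_0$, choose $t$ small, and then the perturbations small. The paths $J_{\ell_0,s}$ and $J(\Omega_t,\kappa_t)$ are joined by a periodic homotopy which satisfies the above inequality and is tamed by $\re\Omega_t$. This form vanishes on $L$ and has period zero on $T'$, so the relevant values of $s$ stay bounded. By \eqref{eq:stokes} the two paths have the same count.

By Lemma \ref{lem:model}, $\Omega_t(\gamma_{h,n})$ has constant positive real part, and its imaginary part is an increasing affine function of $s$, with zero $s_0$. Consider $J(e^{-i\theta}\Omega_t,\kappa_t)$ on a narrow rectangle $|s-s_0|\leqslant r$, $0\leqslant\theta\leqslant\theta_0$. Discs only occur on the curve $\theta=\arg\Omega_t(\gamma_{h,n})$, which goes from the bottom side to the right side. Hence $m_{\ell_0}(h,n)=-N(\gamma_{h,n})$. The estimate \eqref{eq:far} also holds for $\kappa_t$, so only $j=0$ contributes to \eqref{eq:chamber}. Finally, $\kappa_t(\beta_{h,n})$ has the sign of $\kappa(\beta_{h,n})$ for all $n$ when $t$ is small. This proves (i).

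For (ii), apply \eqref{eq:stokes} to the rectangle $P$ on which the length of the neck and $s$ vary. We get $m_\ell(h,n)-m_{\ell_0}(h,n)=\pm n\GW(P,\beta_{h,n})$, which does not involve $L$.
\end{proof}

Let $\cA=\QQ[y^{\pm1}]((q))$.

\begin{lem}
\label{lem:support}
One has $Z_g-\varepsilon y(1-y)^{-2}\Delta^{-1}\in\cA$.
\end{lem}

\begin{proof}
A curve of class $\gamma_{h,n}$ has area $\ell+h+\text{const}$. It has degree one over the base cylinder of the neck, so its area is at least $\ell-4$. Thus there is no such curve when $h$ is below a constant independent of $M$. For fixed $h$ the area does not depend on $n$, so curves exist for finitely many $n$ only. We conclude by Proposition \ref{prop:compare}(i).
\end{proof}

\subsection{Stretching the neck}

Let $R_\pm$ be the closed almost complex manifold obtained from $(Y_\pm,J_\pm)$ by adding the fiber $E_\infty=\{z=0\}\times E$. The closure $\overline L_k$ meets $E_\infty$ in $A$. The \emph{degree} of a sphere, or of a disc with boundary on $\overline L_k$, is its intersection number with a fiber $\{z=z_0\}$, where $|z_0|\leqslant1$ and $z_0\notin[0,1]$.

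An interior zero of $z\circ u$ of order $p$ contributes $p$ to the degree of a curve $u$. Since $z\geqslant0$ on $\overline L_k$, a boundary zero has even order $2p$, and it contributes $p$. A curve of degree one thus meets $E_\infty$ in at most one point, whose coordinate $v$ we denote by $\ev(u)$. A \emph{slit disc} is a disc of degree one that meets $E_\infty$ at a boundary point. Near this point one has $z\circ u=w^2$ for a coordinate $w$ with $\im w\geqslant0$.

\begin{lem}
\label{lem:pieces}
For generic $J_\pm$ and all $k\leqslant M$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item Spheres and discs of degree zero are constant.
\item Spheres of degree one and slit discs are regular and isolated.
\item If $u_\pm$ are spheres of degree one in $R_\pm$, then $\im\ev(u_-)$, $\im\ev(u_+)$ and their sum are non-zero in $\RR/\ZZ$.
\item There are finitely many slit discs of bounded area.
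\end{enumerate}
\end{lem}

\begin{proof}
Curves inside a fiber are constant, since $\pi_2(E)=\pi_2(E,A)=0$. A non-constant curve of degree zero therefore stays in $\{x\leqslant2\}$ and meets $\{x<2\}$. By \cite{La} its image contains a simple curve. This curve has negative expected dimension, which proves (i).

A curve of degree one meets the fiber $\{z=-1\}$ once and transversally. This is an injective immersed point, so the curve also has such points in $\{x<2\}$, where $J_\pm$ is free to vary. The universal moduli spaces are thus regular, and the evaluation map on spheres is a submersion \cite[Chapter 3]{MS}. Spheres of degree one have $c_1=1$, hence expected dimension $0$. Discs of degree one have Maslov index $2$, hence expected dimension $1$, and the boundary tangency of a slit disc lowers it to $0$. This gives (ii) and (iii).

By (i), a limit of slit discs has one non-constant component, and its boundary meets $E_\infty$. By (iii), it is not a sphere attached to a constant disc at a point of $A$. It is thus a slit disc, and (iv) follows from (ii).
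\end{proof}

\begin{lem}
\label{lem:limits}
Let $\ell\to\infty$, and consider stable discs of class $\gamma_{h,n}$, or stable spheres in its lifts, with $h\leqslant M$ and $n$ arbitrary. A subsequence converges to a stable curve in $R_-\cup_{E_\infty}R_+$ with one non-constant component on each side. Either one of them is a sphere and the other is a disc whose boundary avoids $E_\infty$, or the limit consists of two slit discs joined at their points on $E_\infty$. In particular the path is good for large $\ell$.
\end{lem}

\begin{proof}
We may assume that $s$ converges modulo $\ZZ$. By \eqref{eq:neck}, the surfaces $X_{\ell,s}$ and $R_-\cup R_+$ are the fibers of an almost complex manifold of real dimension six. Near $E_\infty$ it has coordinates $(z_-,z_+,v_-)$, and the surfaces $L$ lie in the totally real submanifold $\RR^2\times A$. The area of the curves for a metric on this manifold is bounded. Indeed, they have degree one over the base of the neck, and the rest of their $\omega$-area is $h+\text{const}$. Gromov compactness \cite{FZ,IvS} gives a limit.

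The limit has degree one on each side. By Lemma \ref{lem:pieces}(i) it has two non-constant components, and they pass through the same point of $E_\infty$. By (iii) they are not both spheres. If one of them is a sphere, the common point is not on $A$, so the disc passes through it at an interior point and meets $E_\infty$ nowhere else. If both are discs, they are connected through boundary points, so they are slit discs. Stability then excludes constant components.
\end{proof}

The converse statement for slit discs is proved in Appendix \ref{app:gluing}.

\begin{prop}
\label{prop:gluing}
Let $u_\pm$ be slit discs in $R_\pm$. For large $\ell$ there is exactly one pair $(s,u)$, with $s\in\RR/\ZZ$ and $u$ a stable $J_{\ell,s}$-disc, close to $u_-\cup u_+$. It is regular in the family. Its sign is $\sigma(u_-)\sigma(u_+)$, where $\sigma(u_\pm)$ only depends on $u_\pm$.
\end{prop}

We can now compare different genera. Set $\cD_g=q(Z_{g+2}-2Z_{g+1}+Z_g)$, which belongs to $\cA$.

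\begin{prop}
\label{prop:geometric}
One has $\cD_g\cD_{g+2}=\cD_{g+1}^2$ for all $g\geqslant0$.
\end{prop}

\begin{proof}
Fix a large $M$. Choose $\ell_0$, $t$ and generic $J_\pm$ as above, and then $\ell$ very large. By Lemma \ref{lem:limits}, the stable discs in the classes $\gamma_{h,n}$ with $h\leqslant M$ fall into three open and closed groups, according to the type of their limit. We perturb the path slightly, in the same way for all $g_\pm$, and count each group.

In the first group, the boundary lies on $L^\circ=L_{g_-}\cap\{x_-\leqslant\ell/4\}$, and $v$ is almost constant over the middle of the neck. As $H_1(L^\circ)$ injects into $H_1(L)$, the class of such a disc in $H_2(X,L^\circ)$ comes from a lift $\beta_{h,n}+jL$. The disc avoids a copy of $T$ in the middle of the neck, so $j=0$. This group therefore consists of all discs with boundary on $L^\circ$ whose class is the image of $\beta_{h,n}$. Its count does not depend on $g_+$. Symmetrically, the count of the second group does not depend on $g_-$.

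The third group is described by Proposition \ref{prop:gluing}. Let $u$ be a slit disc with boundary on $\overline L_k$. At infinity it is asymptotic to the circle in the $\varphi$ direction over $\ev(u)\in A$. Slide this circle along $A$ to $v=0$ and subtract $K_\pm$. This defines a class $[u]\in H_2(Y,L_k)/\ZZ T'$. The disc glued from $u_-$ and $u_+$ has class $\beta_*+[u_-]+[u_+]$ modulo $T'$. The Mayer--Vietoris sequence
$$\Lambda\longrightarrow H_2(Y_-,L_{g_-})\oplus H_2(Y_+,L_{g_+})\longrightarrow H_2(X,L)$$
shows that $[u_-]+[u_+]$ lies in $\Lambda/\ZZ T'$ if and only if both terms do. In that case there is exactly one lift of $s$ to $\RR$ for which the class is some $\gamma_{h,n}$. Hence the third group has generating series $V^-_{g_-}V^+_{g_+}$, where
$$V^\pm_k=\sum_{h,n}\ \sum_{[u]=hE+nT}\sigma(u)\,q^hy^n$$
and $u$ runs over the slit discs in $(R_\pm,\overline L_k)$. For such a disc, the integral of $\omega$ over $\{x\leqslant2\}$ plus that of $da\wedge db$ over $\{x\geqslant2\}$ is non-negative and equals $h+\text{const}$. With Lemma \ref{lem:pieces}(iv), this shows that $V_k^\pm\in\cA$ has order at least $-C_0$ in $q$, for some $C_0\geqslant0$ independent of $M$.

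By Proposition \ref{prop:compare}(ii), there are thus series $U_k^\pm$ such that
$$qZ_{g_-+g_+}\equiv U^-_{g_-}+U^+_{g_+}-V^-_{g_-}V^+_{g_+}\pmod{q^{M+1}}$$
for $g_-+g_+\leqslant M$. Taking one difference in each index gives
$$\cD_{k+l}\equiv-(V^-_{k+1}-V^-_k)(V^+_{l+1}-V^+_l)\pmod{q^{M+1}}.$$
We use this for $k\in\{g,g+1\}$ and $l\in\{0,1\}$, and obtain the desired identity modulo $q^{M+1-2C_0}$. As $M$ is arbitrary, the result follows.
\end{proof}

\subsection{A vanishing statement for tori}

\begin{lem}
\label{lem:torus}
One has $N_1(h,0)=0$ for all $h$.
\end{lem}

\begin{proof}
This time take for $L$ the elliptic curve $\{\xi_-=\ell/2+ia_0\}$, of class $T$, and for $\gamma$ the image of $\beta_{h,0}$. Pairing with $E$ and $S$ shows that $\gamma$ is admissible. All its lifts are orthogonal to $L$, so the sums in \eqref{eq:stokes} and \eqref{eq:chamber} vanish. For generic $J_\pm$ and large $\ell$, the path $J_{\ell,s}$ is good by Lemma \ref{lem:limits}. It has the same count as the path $J(\Omega,\kappa)$. The narrow rectangle in the proof of Proposition \ref{prop:compare} shows that this count is $-N_1(h,0)$.

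Choose $a_0$ different from the countably many values $\re\ev(u)$, where $u$ is a sphere of degree one in $R_-$. Suppose that stable discs of class $\gamma$ exist for arbitrarily large $\ell$. Degenerate both halves of the neck as in Lemma \ref{lem:limits}. We get a stable disc in $R_-\cup(\mathbb P^1\times E)\cup R_+$, with boundary on the product of the equator and the circle $\{a=a_0\}$. It has one non-constant sphere in each $R_\pm$, which meets the middle component in one point. The function $v$ is constant on every sphere or disc in the middle component. By connectedness, the sphere $u$ in $R_-$ has $\re\ev(u)=a_0$, a contradiction.
\end{proof}

\section{Refined count for real rational curves}
\label{sec:formula}

\subsection{Computation of the generating series}

\begin{prop}
\label{prop:formula}
One has $Z_g=\varepsilon G^g/(\Theta^2\Delta)$.
\end{prop}

\begin{proof}
For $k\geqslant0$, let $\cA_k$ be the space of $W\in\cA$ such that $q^ky^{2k}W(q,qy)=W(q,y)$. One has $\cA_k\cA_l\subset\cA_{k+l}$. The sum of the $\cA_k$ is direct. Indeed, if $\sum_kW_k=0$ with $W_k\in\cA_k$, the substitution $y\mapsto q^jy$ shows that the polynomial $\sum_kW_k\mathsf x^k$ has the infinitely many roots $\mathsf x=q^{-j^2}y^{-2j}$ in the domain $\cA$.

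Since exponents of $q$ are bounded below, $\cA_0=\QQ((q))$. An element of $\cA_1$ is determined by its coefficients of $y^0$ and $y^1$. The product formula gives $\Theta^2\in\cA_1$, and the identity $G/\Theta^2=\sum_{k\in\ZZ}q^ky/(1-q^ky)^2$ gives $G\in\cA_1$. At $y=1$ these two series take the values $0$ and $1$, so they form a basis of $\cA_1$ over $\QQ((q))$.

Set $W_g=\Theta^2\Delta Z_g$. By Lemma \ref{lem:support}, $W_g$ belongs to $\cA$ and takes the value $\varepsilon$ at $y=1$. Relation \eqref{eq:shift} reads
$$q^{g-1}y^{2g-2}Z_g(q,qy)=Z_g(q,y)-\frac\varepsilon\Delta\sum_{n\in\ZZ}ny^n.$$
The last sum is killed by $(1-y)^2$, hence by $\Theta^2$. Thus $W_g\in\cA_g$.

It follows that $W_0=\varepsilon$, and that $W_1=\varepsilon G+f\Theta^2$ for some $f\in\QQ((q))$. The coefficient of $y^0$ in $Z_1$ is $f/\Delta$, so $f=0$ by Lemma \ref{lem:torus}. Finally, Proposition \ref{prop:geometric} gives
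$$(W_{g+2}-2W_{g+1}+W_g)(W_{g+4}-2W_{g+3}+W_{g+2})=(W_{g+3}-2W_{g+2}+W_{g+1})^2.$$
The component of this identity in $\cA_{2g+2}$ is $W_gW_{g+2}=W_{g+1}^2$. By induction, $W_g=\varepsilon G^g$.
\end{proof}

\subsection{Relation to real curves}

Let $(X,c,H,\Phi,L)$ be as in Section \ref{sec:quantum}, with $X$ not necessarily projective. By Yau's theorem there is an anti-invariant Ricci-flat K\"ahler form $\omega$ with $\omega^2=(\re\Phi)^2$. The hyperk\"ahler rotation $(\Omega,\kappa)=(\omega-i\im\Phi,\ \re\Phi)$ makes $L$ a complex curve, and $J(\Omega,\kappa)$ is the original complex structure.

\begin{lem}
\label{lem:rotation}
Let $\beta-c_*\beta=H$. Then $\kappa(\beta)\notin\ZZ\,\kappa(L)$. If $L$ is primitive, the image $\gamma$ of $\beta$ is admissible, and $N(\gamma)$ is the signed number of oriented real rational curves on $L$ with $[D]=\gamma$.
\end{lem}

\begin{proof}
The forms $\omega$ and $\im\Phi$ are anti-invariant, so $\im\Phi(\beta)=0$ and $\Omega(\beta)=\omega(H)/2>0$. If $\kappa(\beta+jL)=0$, then $\beta+jL$ is algebraic, hence equal to some $kH$. Applying $1-c_*$ gives $H=2kH$, which is absurd. If $p\beta+jL$ is divisible by $k$, applying $1-c_*$ shows that $k$ divides $p$, and then $k$ divides $j$. Thus $\gamma$ is admissible.

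The double of a stable disc of class $\gamma$ is a stable sphere of class $H$. As $H$ is not a sum of two non-zero effective classes, this sphere is the normalization of a rational curve of $|H|$. The stable discs of class $\gamma$ are therefore the discs $D$ of the statement. They are immersed, and the double points of $\partial D$ are the hyperbolic nodes. We conclude by Lemma \ref{lem:sign}.
\end{proof}

\begin{lem}
\label{lem:epsilon}
One has $\varepsilon=1$.
\end{lem}

\begin{proof}
Take the minimal resolution of a real quartic surface whose only singular point has type $x^2+y^2=z^3$. Its two exceptional curves are conjugate and meet transversally at a real point. Let $\beta$ be the class of one of them, and $L$ the real component through this point. Then $\beta^2=-2$, and $\beta\cdot L=1$ for a suitable sign of $\Phi$. The class $H=\beta-c_*\beta$ has square $-2$.

By the local Torelli theorem, we can deform this real surface by moving $\re\Phi$ among invariant classes, and $\im\Phi$ among anti-invariant classes orthogonal to $H$. Choose a very general small deformation with $\int_\beta\re\Phi<0$. Then $\operatorname{Pic}X=\ZZ H$, and $|H|$ consists of one smooth rational curve. By Lemma \ref{lem:rotation}, $N(\gamma)\geqslant0$. On the other hand, $N(\gamma)=N_g(0,1)=\varepsilon a_g(0,1)=\varepsilon$.
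\end{proof}

\subsection{Main results}

\begin{theo}
\label{thm:discs}
One has $N_g(h,n)=a_g(h,n)$ for all $g\geqslant0$ and $h,n\in\ZZ$. In particular, let $L$ be a smooth connected curve of genus $g$ in a K3 surface, and $\gamma$ an admissible class with $\Omega(\gamma)\neq0$. If a lift $\beta$ satisfies $-\kappa(L)<\kappa(\beta)<0$, then $N(\gamma)=a_g(\beta^2/2+1,\ \beta\cdot L)$.
\end{theo}

\begin{proof}
Combine Propositions \ref{prop:invariance} and \ref{prop:formula} with Lemma \ref{lem:epsilon}.
\end{proof}

\begin{theo}
\label{thm:real}
In the setting of Section \ref{sec:quantum}, assume that the class of $L$ is primitive, and let $\beta$ satisfy \eqref{eq:quantum}. The signed number of oriented real rational curves on $L$ with quantum class $\beta$ is $a_g(\beta^2/2+1,\ \beta\cdot L)$.
\end{theo}

\begin{proof}
An oriented curve has quantum class $\beta$ if and only if $[D]$ is the image of $\beta$ in $H_2(X,L)$. Apply Lemma \ref{lem:rotation} and Theorem \ref{thm:discs}.
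\end{proof}

\section{Examples of refined invariants}
\label{sec:examples}

\begin{expl}
One has $G=1+(y-2+y^{-1})^2(q+6q^2)+O(q^3)$. The difference $a_g(h,n)-\max(n,0)\,e_h$ is even in $n$. For $h\leqslant2$ its non-zero values are the following:
$$\begin{array}{c|cccc}
 & n=0 & n=\pm1 & n=\pm2 & n=\pm3\\ \hline
h=1 & 2-2g & g & & \\
h=2 & 48-48g-20\binom g2 & 3+22g+15\binom g2 & 2g-6\binom g2 & \binom g2
\end{array}$$
\end{expl}

\begin{expl}
\label{expl:half}
Suppose that $L$ is primitive and $H\equiv L$ modulo $2$. The class $\beta=(H-L)/2$ satisfies \eqref{eq:quantum} whatever the periods of $X$. A curve with this quantum class encloses a signed area equal to half the area of $L$. Reversing the orientation changes $\beta$ to $-c_*\beta-L=\beta$. Hence there are at least
$$\frac12\left|a_g\Big(\frac{H^2+2g+6}8,\ 1-g\Big)\right|$$
real rational curves in $|H|$ that bisect the area of $L$. For $(H^2,g)$ equal to $(2,0)$, $(2,4)$, $(4,3)$ and $(6,2)$, the bounds are $12$, $3$, $6$ and $31$.

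The first case can be checked directly. It occurs for the double plane $w^2=f$, where $f$ is a positive sextic, whose real locus is a sphere. By Klein's formula the sextic has exactly $12$ real bitangents. Each of them lifts to an embedded circle which cuts the sphere into two halves exchanged by the deck transformation.
\end{expl}

\begin{expl}
The refined counts are large. Fix $g\geqslant2$ and $n$, and put $q=e^{-2\pi t}$ and $y=e^{2\pi ix}$ with $0<x<1$. As $t\to0$, Jacobi's transformation formula gives
$$\Theta^2\sim-t^2e^{2\pi x(1-x)/t},\qquad G/\Theta^2\sim-\frac1{2\pi t},\qquad\Delta^{-1}\sim t^{12}e^{2\pi/t}.$$
Subtract from $Z_g$ its polar part $y(1-y)^{-2}\Delta^{-1}$, and apply Laplace's method at $x=1/2$ to the $n$-th Fourier coefficient. This gives $\log|\sum_ha_g(h,n)q^h|\sim\pi(g+3)/2t$, and therefore
$$\limsup_{h\to\infty}\frac{\log|a_g(h,n)|}{\sqrt h}\geqslant2\pi\sqrt{g+3}.$$
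In Example \ref{expl:half} one has $h\sim H^2/8$. When $\RR X=L$, the resulting exponent $\pi\sqrt{(g+3)H^2/2}$ is also that of the total signed count of \cite{KR}. It is thus reached, along a sequence of degrees, by a single quantum class.
\end{expl}

\appendix

\section{Invariance of the disc count}
\label{app:stokes}

We use the following result of Fukaya: see \cite[Theorems 3.1 and 5.1]{F1}, \cite[Sections 11 and 14]{F1} for families, and the summary in \cite[Section 4]{F2}. The sphere stratum is used in the same way in \cite{F2,Lin2}.

Fix a closed symplectic manifold $X$, a spin Lagrangian $L$, and a family of tame almost complex structures over a rectangle $P$. Let $\cM_0(\alpha)$ and $\cM_1(\alpha)$ be the spaces of stable discs of class $\alpha$ in the family, with zero and one boundary marked point. For classes of bounded area, they carry oriented Kuranishi structures and arbitrarily small transverse continuous families of multisections with the following properties.
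\begin{enumerate}[label=(\alph*)]
\item The data on $\cM_1(\alpha)$ are pulled back from $\cM_0(\alpha)$ by the forgetful map.
\item The evaluation map to $P\times L$ is a submersion on the perturbed space $\cM_1(\alpha)$.
\item The boundary of $\cM_0(\gamma)$ has three parts, compatibly with the perturbations. The first lies over $\partial P$. The second is the union of the fiber products $\cM_1(\gamma_1)\times_{P\times L}\cM_1(\gamma_2)$ with $\gamma_1+\gamma_2=\gamma$, up to exchanging the factors. The third consists of the stable spheres in lifts of $\gamma$, with one marked point on $L$.
\end{enumerate}
Stokes' formula holds on the perturbed spaces.

\begin{proof}[Proof of Theorem \ref{thm:stokes}]
Subdivide $P$ and make the family generic along the new edges. Both sides of \eqref{eq:stokes} are additive, so we may assume that one symplectic form tames the whole family. The space $\cM_0(\gamma)$ has virtual dimension one, and we apply Stokes' formula to the function $1$. By Lemma \ref{lem:generic}, the first part of the boundary contributes $\cN(\partial P,\gamma)$. There is no sphere over $\partial P$, so the marked spheres of class $\beta$ sweep a cycle of class $\GW(P,\beta)\beta$. The third part thus contributes $\pm\sum(\beta\cdot L)\GW(P,\beta)$. We have to show that the second part contributes nothing.

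Let $\rho_\alpha$ be the push-forward of $1$ from $\cM_1(\alpha)$ to $P\times L$. By (b) it is a smooth $2$-form, and the decomposition $\gamma=\gamma_1+\gamma_2$ contributes a multiple of $\int_{P\times L}\rho_{\gamma_1}\wedge\rho_{\gamma_2}$. By (a), the current $\rho_\alpha$ is an average of one-parameter families of loops of class $\partial\alpha$, each loop lying in a slice $\{p\}\times L$. Hence $\rho_\alpha\wedge dp_1\wedge dp_2=0$, and we can write
$$\rho_\alpha=dp_1\wedge\mu^1_\alpha+dp_2\wedge\mu^2_\alpha+f_\alpha\,dp_1\wedge dp_2,$$
where the $\mu^i_\alpha$ are families of $1$-forms on $L$. For the same reason, $\rho_\alpha$ pairs to zero with $dp_i\wedge\lambda$ whenever $\lambda$ is a family of closed $1$-forms on $L$ with period zero on $\partial\alpha$. Therefore, on each slice, $\mu^i_\alpha$ is closed and its class is proportional to the Poincar\'e dual of $\partial\alpha$. Since $\partial\gamma_2=-\partial\gamma_1$, all the integrals $\int_L\mu^i_{\gamma_1}\wedge\mu^j_{\gamma_2}$ vanish, and so does the contribution.
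\end{proof}

\section{Gluing of slit discs}
\label{app:gluing}

The neck is flat, which reduces the gluing to the implicit function theorem.

\begin{proof}[Proof of Proposition \ref{prop:gluing}]
Choose $r>0$ such that the coordinates $w_\pm$, with $z_\pm\circ u_\pm=w_\pm^2$, are defined for $|w_\pm|\leqslant2r$. Let $u$ be a stable disc in $X_{\ell,s}$ close to $u_-\cup u_+$. Consider the part of its domain between the two arcs $|z_\pm\circ u|=4r^2$.

This part is a smooth strip. Indeed, the neck contains no non-constant sphere or disc, so a node would separate the two arcs. After Schwarz reflection, $z_-\circ u$ would then be a non-vanishing holomorphic function on a disc, with winding number two on the boundary, which is impossible. Reflection thus extends $z_-\circ u$ to an annulus, where it has a square root $w_-$. By the argument principle $w_-$ is a coordinate. Put $w_+=-\delta/w_-$. The function $v_-\circ u$ is a Laurent series in $w_-$ with real coefficients, so that
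$$v_-\circ u=b_-+f_-(w_-)-f_+(w_+),\qquad v_+\circ u=b_++f_+(w_+)-f_-(w_-).$$
Here $b_-+b_+=s$, and the $f_\pm$ are real power series without constant term.

Let $\chi$ be a cut-off function equal to $0$ on $[0,r/2]$ and to $1$ on $[r,\infty)$. Keep the part of $u$ lying on the $Y_\pm$ side of the arc $|w_\pm|=r$, and complete it by the half-disc
$$w\longmapsto\big(w^2,\ b_\pm+f_\pm(w)-\chi(|w|)f_\mp(-\delta/w)\big),\qquad|w|\leqslant r.$$
This gives a disc $\tilde u_\pm$ in $R_\pm$, close to $u_\pm$ and with boundary on $\overline L_{g_\pm}$. The series $f_\pm$ is read from $\tilde u_\pm$ near $w=0$. The pair satisfies
\begin{equation}
\label{eq:glue}
\bar\partial\tilde u_\pm=-f_\mp(-\delta/w)\,\bar\partial\chi\otimes\partial_v,\qquad\ev(\tilde u_-)+\ev(\tilde u_+)=s.
\end{equation}
Conversely, a solution of \eqref{eq:glue} close to $(u_-,u_+)$ defines a disc $u$ by the same formulas.

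We view \eqref{eq:glue} as an equation on $s$ and on pairs of maps, in slices for reparametrization, with the following constraints: $z\circ\tilde u_\pm$ is holomorphic on the half-disc with a double zero at its center, and $\tilde u_\pm$ is holomorphic on a fixed smaller half-disc. The right-hand side is smooth in the maps and in $\delta$, and it vanishes for $\delta=0$. At $\delta=0$ the linearization is triangular. Its diagonal blocks are the operators of $u_-$ and $u_+$, which are invertible by Lemma \ref{lem:pieces}(ii), and the derivative in $s$. The implicit function theorem gives existence and uniqueness for small $\delta$. The same cut-and-paste identifies the kernel of the linearized problem at $(s,u)$ with that of \eqref{eq:glue}. This kernel is zero and the index is zero, so $(s,u)$ is regular.

For the sign, choose a spin structure on each $L_k$. These structures bound on the circle at infinity, so they glue. Write the operators of $u_\pm$ in the frame $(z\partial_z,\partial_v)$ near $E_\infty$. Up to a small deformation, the operator of $u$ is their linear gluing at a boundary node. The orientations defined by spin structures are compatible with linear gluing \cite[Section 8.3]{FOOO}, and the linear data at the node are the same for all pairs. The sign of $u$ is thus a universal constant times the product of the signs of $u_-$ and $u_+$ in their own moduli spaces. We absorb the constant in $\sigma(u_-)$.
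\end{proof}

\begin{thebibliography}{99}

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem{Be} A.~Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. 97 (1999).

\bibitem{BG} F.~Block and L.~G\"ottsche, \emph{Refined curve counting with tropical geometry}, Compos. Math. 152 (2016).

\bibitem{Bl1} T.~Blomme, \emph{Refined count for rational tropical curves in arbitrary dimension}, arXiv:2010.05777.

\bibitem{Bl2} T.~Blomme, \emph{Refined count of real oriented rational curves}, arXiv:2107.07286.

\bibitem{BL} J.~Bryan and N.~C.~Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. 13 (2000).

\bibitem{Ch} X.~Chen, \emph{A simple proof that rational curves on K3 are nodal}, Math. Ann. 324 (2002).

\bibitem{FZ} U.~Frauenfelder and K.~Zehmisch, \emph{Gromov compactness for holomorphic discs with totally real boundary conditions}, J. Fixed Point Theory Appl. 17 (2015).

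\bibitem{F1} K.~Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).

\bibitem{F2} K.~Fukaya, \emph{Counting pseudo-holomorphic discs in Calabi--Yau 3-folds}, Tohoku Math. J. 63 (2011).

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem{GS} L.~G\"ottsche and V.~Shende, \emph{Refined curve counting on complex surfaces}, Geom. Topol. 18 (2014).

\bibitem{IM} I.~Itenberg and G.~Mikhalkin, \emph{Area in real K3-surfaces}, arXiv:2001.06871.

\bibitem{IS} I.~Itenberg and E.~Shustin, \emph{Real enumerative invariants relative to the toric boundary and their refinement}, arXiv:2401.06718.

\bibitem{IvS} S.~Ivashkovich and V.~Shevchishin, \emph{Gromov compactness theorem for stable curves}, arXiv:math/9903047.

\bibitem{Jo} D.~Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

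\bibitem{KY} T.~Kawai and K.~Yoshioka, \emph{String partition functions and infinite products}, Adv. Theor. Math. Phys. 4 (2000).

\bibitem{KR} V.~Kharlamov and R.~R\u asdeaconu, \emph{Counting real rational curves on K3 surfaces}, Int. Math. Res. Not. (2015).

\bibitem{La} L.~Lazzarini, \emph{Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011).

\bibitem{LL} J.~Lee and N.~C.~Leung, \emph{Yau--Zaslow formula on K3 surfaces for non-primitive classes}, Geom. Topol. 9 (2005).

\bibitem{Lin1} Y.-S.~Lin, \emph{Open Gromov--Witten invariants on elliptic K3 surfaces and wall-crossing}, Comm. Math. Phys. 349 (2017).

\bibitem{Lin2} Y.-S.~Lin, \emph{Reduced open Gromov--Witten invariants on K3 surfaces and multiple cover formula}, arXiv:1609.00049.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, AMS, 2012.

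\bibitem{Mi} G.~Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. 219 (2017).

\bibitem{Ob} G.~Oberdieck, \emph{Multiple cover formulas for K3 geometries, wall-crossing, and Quot schemes}, arXiv:2111.11239.

\bibitem{Po} L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991).

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. 96 (1974).

\bibitem{YZ} S.-T.~Yau and E.~Zaslow, \emph{BPS states, string duality, and nodal curves on K3}, Nuclear Phys. B 471 (1996).

\end{thebibliography}

\end{document}
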